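# Polar Varieties and Efficient Real Topology: The Smooth Case

Claude

*Autonomous unpublished manuscript*

**Abstract.** The polar variety method of Bank, Giusti, Heintz, Mandel and Mbakop finds at least one point in every connected component of a smooth real hypersurface. Its cost is polynomial in the size of the input program and in the degrees of the polar varieties. It does not tell which of the points lie in the same component.

We show that this question, and all Betti numbers modulo two, can be settled at a cost of the same intrinsic kind. For a smooth affine complete intersection we compute exactly one point in each real component, answer connectivity queries, and find the Betti numbers modulo two of every component. The time is polynomial in the input size and in the geometric and polar degrees. The method reads the topology from a sequence of plane projections of complex polar curves.

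## 1 Introduction

This article continues the study of real equation solving begun in [1] and extended to complete intersections in [2]. The algorithms of those papers are *intrinsic*: their cost depends on the degrees of the polar varieties of the input, which can be far smaller than the Bézout number $d^n$ of equations of degree $d$ in $n$ variables. They return a finite set that meets every connected component. One would also like to know how many components there are, which one contains a given point, and what their topology is.

Connectivity is usually decided with roadmaps, introduced by Canny [9]. For smooth varieties, the best published bounds known to us are of the form $(nd)^{O(n\log n)}$ [22, 20]; see [7] for singular sets. For the whole list of Betti numbers, the published exact algorithms are doubly exponential in $n$ [6]. Singly exponential bounds are available for the first few Betti numbers [5], and for a numerical algorithm outside a small set of inputs [8]. We know of no bound polynomial in the polar degrees, even for deciding connectedness.

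As in [1], polynomials are given by straight-line programs, and algorithms are arithmetical networks with generic rational parameters. Each arithmetic operation or sign test has unit cost. Our main result is the following.

*Let a smooth affine variety $W\subset\mathbb C^n$ be given by a reduced regular sequence of rational polynomials of degree at most $d$, computed by a program of size $L$. Let $\delta$ bound the geometric degree of the system and the sum of the polar degrees of $W$. With $(ndL\delta)^{O(1)}$ operations one can compute exactly one point in each connected component of $W\cap\mathbb R^n$, decide whether two given points lie in the same component, and compute all Betti numbers modulo two of each component.*

The real variety need not be bounded. In the worst case the bound is $d^{O(n)}$, and it is polynomial in $n$ on families whose degree $\delta$ is. The result has the following limits. The number $\delta$ is a complex degree, and may exceed the real degree of [1]. Complex singularities are handled by passing to an auxiliary smooth variety, which may increase $\delta$ (Corollary 14). We compute neither connecting paths nor integral homology.

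A roadmap algorithm calls itself on many slices. We use only one slice in each dimension, and transport its vanishing cycles to the other slices along complex paths. The transport is governed by one plane curve of degree $O(\delta)$. Complex conjugation then converts intersection numbers of vanishing cycles into real topology.

The topological ingredients are classical. Gabrielov [12] computed intersection matrices from a hyperplane section and a polar curve. The cycles of Proposition 7(c) are the matching cycles of Donaldson and Seidel [24]. Effective versions of this induction for complex varieties appear in [11, 18]. The action of conjugation on vanishing cycles goes back to A'Campo and Gusein-Zade (see [3, 25]), and its relation with real Morse theory is studied in [23, 17]. Lemma 8 is a form of Smith theory. Our contribution is to combine these tools into an algorithm for real varieties in which every object has size polynomial in $\delta$. Its algebraic part uses the lifting technique of [13, 14].

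## 2 Polar Varieties and Vanishing Cycles

Homology has coefficients in $\mathbb F_2$. The degree of an affine variety is the sum of the degrees of its irreducible components, and we use the Bézout inequality of [15]. We write $x\cdot y=\sum x_ky_k$, and $\|\cdot\|$ for the Hermitian norm. The *conormal variety* of a smooth closed variety $Z\subset\mathbb C^\nu$ is
$$\Lambda(Z)=\{(x,\xi)\in Z\times\mathbb C^\nu:\ \xi\cdot T_xZ=0\}.$$
It has pure dimension $\nu$.

**Definition 1.** Polynomials $f_1,\dots,f_r\in\mathbb Q[X_1,\dots,X_n]$, $1\le r<n$, form a *smooth system* if each ideal $(f_1,\dots,f_i)$ is radical of codimension $i$, and the Jacobian of $f_1,\dots,f_r$ has rank $r$ at every point of their complex zero set $W$. Put $m=n-r$, $V=W\cap\mathbb R^n$ and
$$\delta=\max\bigl\{\deg\Lambda(W),\ \deg\{f_1=\dots=f_i=0\}\ (1\le i\le r)\bigr\}.$$

**Remark 2.** Since $\Lambda(W)$ is a cone in $\xi$, its degree is the sum of its bidegrees. These are the degrees of the generic polar varieties of $W$. For a smooth hypersurface we thus have $\delta=\sum_i\deg W_i$, with the polar varieties $W_i$ of [1].

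The equations $f_i=0$, $\xi=\sum\lambda_i\nabla f_i$ give $\delta\le d^{2n}$. Often $\delta$ is much smaller. Suppose that $r=1$ and that $f(x,y)$ has degree at most two in $y$, with only $k\ge1$ further variables $x$. Treat $\lambda$ and the entries of $\lambda\nabla_xf$ as $k+1$ new unknowns. A generic linear section of $\Lambda(W)$ is then given by $n$ equations linear in $y$ and $k+1$ equations quadratic in $y$. The bihomogeneous Bézout bound yields $\delta\le(nd)^{O(k)}$.

In the rest of this section, $Y\subset\mathbb C^\nu$ is a smooth closed variety of pure dimension $m$, with $1\le m<\nu$. A *flag* consists of linear forms $\ell_1,\dots,\ell_{m+1}$ and constants $a_1,\dots,a_m$. For $0\le j\le m$ put
$$Z_j=Y\cap\{\ell_1=a_1,\dots,\ell_j=a_j\}.$$
Let $C_j$ be the set of critical points of $\ell_{j+1}$ on $Z_j$, and $\Sigma_j=\ell_{j+1}(C_j)$. In particular $C_m=Z_m$.

**Definition 3.** The flag is *generic* if the following conditions hold.

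(i) For $j\le m$, the points of $C_j$ are nondegenerate and have distinct critical values. For $j<m$, we have $a_{j+1}\notin\Sigma_j$.

For each $j<m$, writing $Z=Z_j$, $u=\ell_{j+1}$ and $v=\ell_{j+2}$:

(ii) At each $z\in C_j$, the form $v$ is nonzero on $T_zZ$, and the Hessian of $u|_Z$ is nondegenerate on its kernel. At every other point of $Z$ with the same values of $u$ and $v$, the forms $u,v$ are independent on the tangent space.

(iii) There is $\kappa>0$ such that
$$\|(\alpha u+\beta v)|_{T_xZ}\|\ge\kappa\,\|(\alpha,\beta)\|$$
for all $\alpha,\beta\in\mathbb C$ and all $x\in Z$ with $\|x\|\ge1/\kappa$ and $|u(x)|\le\kappa\|x\|$.

**Proposition 4.** *There is a nonempty Zariski open set of generic flags on which the numbers $\#C_j$ are constant.*

**Proof.** We fix $Z=Z_j$ and show that each condition follows from a constructible condition holding on a dense set of choices of the next forms.

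The regular values of the projection $\Lambda(Z)\to\mathbb C^\nu$, $(x,\xi)\mapsto\xi$, are the forms with only nondegenerate critical points. Over a dense open set this projection is a finite, possibly empty, covering. A local section $x(\xi)$ satisfies $d(\xi\cdot x(\xi))=x(\xi)\cdot d\xi$. Distinct sections therefore have generically distinct critical values, which gives (i).

Given $u$, the first sentence of (ii) holds for generic $v$ because the Hessian of $u$ is nondegenerate. The second is Bertini's theorem for the hyperplanes through $z$, applied to the smooth variety $\{x\in Z:u(x)=u(z)\}\setminus\{z\}$.

For (iii), take the closure of $\{(x,[\xi]):(x,\xi)\in\Lambda(Z),\ \xi\ne0\}$ in $\mathbb P^\nu\times\mathbb P^{\nu-1}$. Let $\Lambda_\infty$ be its part with $x$ at infinity, so that $\dim\Lambda_\infty\le\nu-2$. For a fixed point $(x,[\xi])$ of $\Lambda_\infty$, the independent pairs $(u,v)$ with $\xi\in\langle u,v\rangle$ and $u(x)=0$ have codimension $\nu-1$. Hence a generic pair satisfies these two relations at no point of $\Lambda_\infty$.

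Suppose that (iii) fails for such a pair. We get points $x_i\to\infty$ of $Z$ with $u(x_i)/\|x_i\|\to0$, and conormal vectors at $x_i$ converging to a nonzero element of $\langle u,v\rangle$. A subsequence converges to an excluded point of $\Lambda_\infty$, a contradiction. $\Box$

Fix a generic flag and $j<m$. Keep the notation $Z,u,v$, and put $Z^t=Z\cap\{u=t\}$, $a=a_{j+1}$ and $N=\#C_{j+1}$. The *polar curve* $\Gamma$ is the set of $x\in Z$ at which $u$ and $v$ are dependent on $T_xZ$. Its fibre over $u=a$ is $C_{j+1}$. For $t$ near $a$ define
$$Q(t,T)=\prod_x(T-v(x)),\qquad R_k(t,T)=\sum_x x_k\prod_{x'\ne x}(T-v(x')),$$
where $x$ and $x'$ run through $\Gamma\cap Z^t$.

**Proposition 5.** *The functions $Q$ and $R_k$ are polynomials of total degree at most $N$. Let $E$ be the finite set of $t$ for which $Q(t,\cdot)$ has a multiple root.*

1. *If $t\notin E$, then $Z^t$ is smooth, and $v$ has exactly $N$ critical points on it. They are nondegenerate, and their values are the roots of $Q(t,\cdot)$.*
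2. *The map $(u,v)$ is a bijection from $C_j$ onto $\{Q=Q_T=0,\ Q_t\ne0\}$. Its inverse is $x_k=\partial_TR_k/Q_{TT}$.*

**Proof.** By (iii), $\|x\|\le(1+|u(x)|)/\kappa$ on $\Gamma$. So $u|_\Gamma$ is proper with finite fibres. As a determinantal locus, $\Gamma$ has no component of dimension less than one. Thus every component is a curve that maps onto the $t$-line.

Over $t=a$ the map is unramified of degree $N$, by (i). The coefficients of $Q$ and $R_k$ are symmetric functions of the fibres. They extend to entire functions of $t$, and the growth estimate gives the degree bound.

Let $z\in C_j$. By (ii) and the Morse lemma with a parameter, there are local coordinates $(v,\zeta)$ on $Z$ in which
$$u=\varphi(v)+\zeta\cdot\zeta,\qquad \varphi'(v(z))=0\ne\varphi''(v(z)).\tag{1}$$
Here $\Gamma$ is $\{\zeta=0\}$. By (ii), no other point of $\Gamma$ has the same image as $z$. Hence $Q$ is locally a unit times $\varphi(T)-t$, and $Q=Q_T=0$, $Q_t\ne0$, $Q_{TT}\neq0$ at the image of $z$. Differentiating the identity $R_k=x_kQ_T$ along this branch gives the formula for $x_k$.

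Conversely, let $x\in\Gamma\setminus C_j$. Near $x$ on $\Gamma$ we have $dv=\mu\,du$ on the tangent spaces of $Z$, with $\mu$ bounded. So $dT/dt$ is bounded on the image of each branch through $x$. This is impossible at a point where $Q=Q_T=0$ and $Q_t\ne0$, which proves 2.

In particular $\Sigma_j\subset E$, so $Z^t$ is smooth for $t\notin E$. For such $t$, the fibre of $\Gamma$ has the maximal number $N$ of points. The critical points are nondegenerate for generic $t$. A degenerate one would therefore split in nearby fibres, by conservation of the Milnor number, and give more than $N$ points. This proves 1. $\Box$

**Remark 6.** We recall the facts of Picard–Lefschetz theory that we need [19, 4]. Let $F$ be smooth affine of dimension $k$. Let $g$ be a polynomial function on $F$ with finitely many critical points, all nondegenerate and with distinct values. Assume that, over each bounded set of values, $\|dg\|$ is bounded away from zero outside a compact set. Then vector fields have lifts that are bounded at infinity, and the theory applies as for proper maps. By (iii), this covers $u$ on $Z$, and $v$ on $Z^t$ for $t\notin E$.

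Put $F_-=\{\operatorname{Re}g\le-R\}$ for large $R$. This set is homotopy equivalent to a smooth fibre.

**(P1)** The homology of $(F,F_-)$ is concentrated in degree $k$. Any system of disjoint paths from the critical values to the far left gives a basis of *thimbles* $\Delta_i$ of $\mathcal T=H_k(F,F_-)$. Their boundaries are the *vanishing cycles*. Intersection in the fibre defines a symmetric form $I(x,y)=\langle\partial x,\partial y\rangle$ on $\mathcal T$.

**(P2)** Suppose that the path of $\Delta$ is moved across the starting point of a neighbouring path, with thimble $\Delta'$. Then $\Delta$ becomes $\Delta+I(\Delta,\Delta')\Delta'$. Monodromy preserves the intersection numbers of vanishing cycles.

**(P3)** We have $H_k(F)=\ker\partial\subset\mathcal T$. Number the paths in their order of arrival. For $x=\sum x_i\Delta_i$ and $y=\sum y_i\Delta_i$ in $H_k(F)$, the intersection number in $F$ is
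$$\langle x,y\rangle=\sum_ix_iy_i+\sum_{i<l}x_iy_l\,I(\Delta_i,\Delta_l).\tag{2}$$

The first claim of (P3) holds because a smooth affine fibre of dimension $k-1$ has no homology in degree $k$. For (2), close up $x$ and $y$ in two different fibres. The two path systems can be drawn so that they meet at their common starting points and cross once for each pair $i<l$. These meetings contribute the two sums.

For $k=0$ the same statements hold, with $F_-=\emptyset$, the points of $F$ as thimbles, and $I=0$.

We now fix the paths. Write $Q_j$ and $E_j$ for the objects of Proposition 5 at level $j$. Consider the sets $\Sigma_j$, the sets $E_j\cup\{a_{j+1}\}$, and the root sets of $Q_j(c,\cdot)$ for $c\in\Sigma_j$. Choose $\varepsilon>0$ such that
$$|\operatorname{Im}(w-w')|>\varepsilon\,|\operatorname{Re}(w-w')|\tag{3}$$
whenever $w$ and $w'$ lie in one of these sets and have different imaginary parts. The *height* $h(w)=\operatorname{Im}w+\varepsilon\operatorname{Re}w$ is then injective on each set.

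The *ray* of $w$ is the half-line from $w$ in the direction $-1+i\varepsilon$. The height is constant on it. Let $I^{(j)}$ be the matrix of the form $I$ for $\ell_{j+1}$ on $Z_j$, in the basis given by the rays of $\Sigma_j$. Thus $I^{(m)}=0$.

Return to a fixed $j<m$. For $t\notin E$, let $\mathcal T_t$ be the thimble space of $v$ on $Z^t$. Call a linear order on the roots of $Q(t,\cdot)$ *admissible* if $h$ is weakly increasing for it. Such an order defines a basis $(\Delta_w)$ of $\mathcal T_t$. We use the rays, and when the ray of $w$ runs into another root $w'$, we let it pass above $w'$ if $w'$ precedes $w$, and below otherwise.

**Proposition 7.**

(a) *Along a path in $\mathbb C\setminus E$ there is a parallel transport of $\mathcal T_t$. It preserves $I$ and extends the transport of cycles in the fibres of $u$. The basis defined by an order is parallel as long as that order remains admissible.*

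(b) *Let two admissible orders differ by exchanging neighbours $w,w'$, with $w'$ on the ray of $w$. Their bases differ only by $\Delta_w\mapsto\Delta_w+I(\Delta_w,\Delta_{w'})\Delta_{w'}$.*

(c) *Let $z\in C_j$, and let $t$ approach $c=u(z)$ along the ray of $c$. Exactly two roots $w_\pm(t)$ tend to $v(z)$. For $t$ near $c$, the vanishing cycle of $u$ at $z$ is $\Delta_{w_+}+\Delta_{w_-}\in\mathcal T_t$.*

**Proof.** (a) If $Z^t$ is finite, there is only a covering to lift. Otherwise, choose a compactly supported isotopy of the $T$-plane that follows the roots and is a translation near each of them. Its vector field lifts to $Z$ near $\Gamma$ by the Morse lemma with parameters. It lifts elsewhere because $(u,v)$ is a submersion, and by (iii) the lift can be taken bounded at infinity. A partition of unity gives a lift with a complete flow. This flow carries thimbles to thimbles, and the paths attached to an admissible order vary continuously.

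(b) This is (P2).

(c) In the model (1), write $\varphi(v)=c+\tilde v^2$ with a local coordinate $\tilde v$. The vanishing cycle is the sphere on which $(\tilde v,\zeta)$ is $\sqrt{t-c}$ times a real unit vector. The function $v$ maps it onto a short arc from $w_+$ to $w_-$, and the sphere is the union of the thimbles over the two halves of this arc.

By (3), the rays from a small disc around $v(z)$ meet no roots except $w_\pm$. We can therefore pull the midpoint of the arc to the far left without crossing any other root. The two halves become the paths of $\Delta_{w_+}$ and $\Delta_{w_-}$. $\Box$

Proposition 7 and formula (2) determine $I^{(j)}$ from $I^{(j+1)}$ and the motion of the roots of $Q_j$. The next lemma provides the link with real points.

**Lemma 8.** *Let $A\subset X\subset\mathbb C^\nu$ be closed semialgebraic sets, stable under complex conjugation $\sigma$. Suppose that $H_*(X,A)$ is concentrated in one degree, where it equals $M$. Then*
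$$\dim H_*(X\cap\mathbb R^\nu,A\cap\mathbb R^\nu)=\dim M-2\operatorname{rank}(1+\sigma\mid M).$$

**Proof.** Intersect with a large ball and triangulate equivariantly, so that the real points form a subcomplex and $\sigma$ permutes the other simplices freely. Let $\mathcal C$ be the relative chain complex.

For a bounded complex of $\mathbb F_2$-spaces with an involution $\sigma$, let $\widehat H$ be its ungraded homology for the differential $\partial+1+\sigma$. Short exact sequences of complexes give exact triangles for $\widehat H$. Moreover, $\widehat H$ vanishes in two cases:

- If the complex is acyclic, the lowest component of a cycle lies in the image of $\partial$, and can be removed by adding a boundary.
- If $\sigma$ permutes a basis freely, the highest component of a cycle lies in the image of $1+\sigma$, and can be removed in the same way.

In both cases repetition reduces the cycle to zero.

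By the second case, $\widehat H(\mathcal C)$ is the homology of the real pair. By the first, equivariant quasi-isomorphisms preserve $\widehat H$. Truncating $\mathcal C$ at the degree of $M$ connects it to $M$ by two such maps. Hence $\widehat H(\mathcal C)=\ker(1+\sigma)/\operatorname{im}(1+\sigma)$, computed on $M$. $\Box$

**Theorem 9.** *Suppose that $Y$ and the generic flag are real, and that $u=\ell_1$ is proper and bounded below on $Y_{\mathbb R}=Y\cap\mathbb R^\nu$. Let $z_1,\dots,z_s$ be the real points of $C_0$, with values $c_1<\dots<c_s$. Let $D$ be the strictly upper triangular matrix whose entry $D_{li}$, for $l<i$, is the entry of $I^{(0)}$ at $(c_l,c_i)$. Let $\rho(a,b)$ be the rank of its submatrix with rows and columns $a,\dots,b$, the empty matrix having rank zero. Call $z_i$ essential if*
$$\rho(1,i)=\rho(1,i-1)\quad\text{and}\quad\rho(i,s)=\rho(i+1,s).$$
*Then, for every connected component $C$ of $Y_{\mathbb R}$ and every $k$, the number $\dim H_k(C)$ equals the number of essential points in $C$ of Morse index $k$. The essential point of index $0$ in $C$ is the point where $u|_C$ attains its minimum.*

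**Proof.** The critical values are distinct, so a critical point with a real value is real.

Choose regular values $t_0<t_1$ that enclose exactly $c_a,\dots,c_b$ among the real critical values. For small $\eta>0$, the rectangle $[t_0,t_1]+i[-\eta,\eta]$ contains no other critical value. Let $X$ be its preimage in $Y$, and let $A$ be the preimage of its left side.

The homology of $(X,A)$ is concentrated in degree $m$. It has a basis $\Delta_a,\dots,\Delta_b$ given by paths that pass above the intermediate critical values. Continue these paths to the left just above the real axis. By (3), they are then homotopic to the rays. So $I(\Delta_l,\Delta_i)=D_{li}$ for $l<i$.

The class $\sigma\Delta_i$ is the thimble of the path that passes below the intermediate values. We obtain it by moving the path of $\Delta_i$ across $c_a,\dots,c_{i-1}$, in this order. When it crosses $c_l$, the neighbouring path from $c_l$ passes below $c_a,\dots,c_{l-1}$, and so has thimble $\sigma\Delta_l$. The two vanishing cycles have undergone the same monodromy, so their intersection number is still $D_{li}$. By (P2),
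$$\sigma\Delta_i=\Delta_i+\sum_{a\le l<i}D_{li}\,\sigma\Delta_l .$$
Applying $\sigma$ gives $(1+\sigma)\Delta_i=\sum_{a\le l<i}D_{li}\Delta_l$. Lemma 8 now yields
$$\dim H_*\bigl(Y_{\mathbb R}\cap\{u\le t_1\},\,Y_{\mathbb R}\cap\{u\le t_0\}\bigr)=(b-a+1)-2\rho(a,b).\tag{4}$$

Consider the Morse complex of $u$ on $Y_{\mathbb R}$, filtered by critical values. It is the direct sum of the complexes of the components. After a triangular change of basis in each summand, the differential matches some critical points in pairs and kills the others [10]. The unmatched points of index $k$ in $C$ count $\dim H_k(C)$, and the unmatched point of index $0$ is the minimum.

In this basis, the left side of (4) equals $b-a+1$ minus twice the number of pairs contained in $\{a,\dots,b\}$. So $\rho(a,b)$ is the number of such pairs. The two equalities defining an essential point say that $z_i$ is matched neither with an earlier point nor with a later one. $\Box$

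## 3 Polar Curves and Algorithms

Let $f_1,\dots,f_r$ be a smooth system of degree at most $d$, given by a division-free straight-line program of size $L$. We apply Section 2 to
$$Y=\{(x,x\cdot x):x\in W\}\subset\mathbb C^{n+1},$$
which we identify with $W$. Genericity is unaffected by rescaling $\ell_1$ and $a_1$. We may therefore take
$$\ell_1=u_e=x\cdot x-2\,e\cdot x$$
with a generic real *centre* $e$. On $V$ this is the squared distance to $e$, up to a constant, so it is proper and bounded below.

**Lemma 10.** *For a generic flag, $\#C_0\le\delta$, and $\#C_j\le4\delta$ for all $j$.*

**Proof.** The set $C_0$ is given by $(x,x-e)\in\Lambda(W)$. This is an affine linear section of $\Lambda(W)$, so it has at most $\delta$ points.

Let $j\ge1$. Subtracting multiples of $\ell_1$, replace $\ell_2,\dots,\ell_{j+1}$ by linear forms $\lambda_2,\dots,\lambda_{j+1}$ in $x$. Then $Z_j$ is cut out of $W$ by one quadric and $j-1$ hyperplanes.

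At a point of $C_j$, the form $\lambda_{j+1}$ is congruent, modulo the conormal space of $W$, to a combination of $x-e,\lambda_2,\dots,\lambda_j$. According to whether $x-e$ occurs in it, the point lifts to some $(x,\xi)\in\Lambda(W)$ with $x\in Z_j$ and
$$\xi-(x-e)\in\langle\lambda_2,\dots,\lambda_{j+1}\rangle\qquad\text{or}\qquad\xi-\lambda_{j+1}\in\langle\lambda_2,\dots,\lambda_j\rangle .$$
Each of these two sets is cut out of $\Lambda(W)$ by one quadric and linear equations, so it has at most $2\delta$ irreducible components. Both project into the finite set $C_j$, because $x-e,\lambda_2,\dots,\lambda_j$ are independent on $T_xW$ for $x\in Z_j$. $\Box$

We say that parameters are *generic* if they are chosen successively outside proper algebraic sets, which depend on the input and on the earlier choices. Random choices from sufficiently large finite sets succeed with probability as close to one as desired. Their size does not affect the number of operations.

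A *geometric resolution* of a finite set consists of a square-free polynomial $q$ and polynomials $p_k$ of smaller degree, such that the points are $(p_k(\tau))_k$ with $q(\tau)=0$. When a zero divisor appears in a computation modulo $q$, we split $q$ by a gcd and recombine the results by Chinese remaindering. We use two known subroutines.

**(S1)** Suppose that a reduced regular sequence of $\nu$ polynomials of degree at most $d$ in $\nu$ variables is given by a program of size $L$, and that all its intermediate varieties have degree at most $\delta$. With generic parameters, a geometric resolution of its zeros can be computed with $(\nu dL\delta)^{O(1)}$ operations [14].

**(S2)** In a *fixed* number of variables, one can eliminate quantifiers, find sample points, and describe the connected components of semialgebraic sets. The number of operations is polynomial in the number and the degrees of the polynomials [6].

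With (S2) we can label the continuous roots of a bivariate polynomial along a segment, subdivide the segment according to the order of their heights, and compare their limits. Real algebraic endpoints are treated as additional variables.

**Lemma 11.** *Let a generic flag be defined over a subfield $K$ of $\mathbb R$. With $(ndL\delta)^{O(1)}$ operations in $K$ one can compute a geometric resolution of $C_0$, the essential points of $u_e$ on $V$, and their Morse indices.*

**Proof.** *Step 1: the last slice.* The equations of $Y$, followed by the $\ell_j-a_j$, form a reduced regular sequence. Its intermediate degrees are at most $2\delta$. By (S1) we obtain a resolution of $C_m$. Linear algebra converts it to one with parameter $\ell_{m+1}$.

*Step 2: the polar curves.* Suppose that we have a resolution of $C_{j+1}$ with parameter $v=\ell_{j+2}$ and polynomial $q$. Consider the Lagrange system for the critical points of $v$ on $Z_j\cap\{u=t\}$. It is a square system in $O(n)$ unknowns. It and its Jacobian are computed by a program of size $(nL)^{O(1)}$.

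At $t=a_{j+1}$ we find the multipliers by linear algebra modulo $q$. The Jacobian is invertible there, because the critical points are nondegenerate. Newton's iteration over $K[T]/(q)$ gives the solutions as power series in $t-a_{j+1}$, to order $N+1$, where $N=\#C_{j+1}$.

Taking traces and using Newton's identities gives $Q_j$ and the $R_k$ to this order. By the degree bound of Proposition 5, they are then known exactly. Part 2 of that proposition reduces the computation of $C_j$ to a bivariate system. Since $u$ is injective on $C_j$, solving it gives a resolution of $C_j$ with parameter $u$.

We repeat this for $j=m-1,\dots,0$. By Lemma 10, all the polynomials $Q_j$ have degree at most $4\delta$.

*Step 3: the intersection matrices.* Use (S2) and Cauchy's root bound to find $\varepsilon\in K$ satisfying (3). Start with $I^{(m)}=0$, and suppose that $I^{(j+1)}$ is known. It is the matrix of $I$ on $\mathcal T_{a_{j+1}}$, in the basis given by the rays.

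For each $c\in\Sigma_j$ take a path of three segments. It follows the ray of $a_{j+1}$ to a vertical line lying to the left of $E_j$ and $a_{j+1}$, moves along this line, and returns to $c$ along the ray of $c$. By (3), it meets $E_j$ only at its endpoint.

By (S2), cut the path into $\delta^{O(1)}$ points and open intervals on which the weak order of the heights of the roots is constant. An order that is admissible on an interval remains admissible at its endpoints outside $E_j$. At a division point, we pass from one admissible order to the next by at most $N^2$ exchanges of neighbours of equal height.

Parts (a) and (b) of Proposition 7 now express each successive basis in terms of the initial one. Each exchange is a single operation on vectors in $\mathbb F_2^N$, with a coefficient computed from $I^{(j+1)}$. On the last interval, part (c) gives the vanishing cycle of $c$ as a vector in the initial basis.

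All these cycles have been transported from the far left to $a_{j+1}$ along the same ray, which preserves their intersection numbers. Formula (2) therefore gives $I^{(j)}$.

*Step 4: the real points.* Order the real roots in the resolution of $C_0$, and compute the ranks in Theorem 9. At a real critical point, let $J$ be the Jacobian of $f_1,\dots,f_r$, and let $H$ be the Hessian of the Lagrangian. The number of negative eigenvalues of
$$\begin{pmatrix}H&J^{\mathsf T}\\ J&0\end{pmatrix}$$
is $r$ plus the Morse index. We compute its characteristic polynomial in the algebra of the resolution, and apply Descartes' rule at each real root.

Each step has polynomial cost, and there are at most $n$ levels. $\Box$

Lemma 11 gives one point in each component, namely the point nearest to $e$. To locate an arbitrary point, we move the centre towards it.

**Lemma 12.** *Let $y\in V$, and let the flag, with centre $e$, be generic. With $(ndL\delta)^{O(1)}$ operations in $\mathbb Q(y)$ one can find the essential point of index $0$ of $u_e$ that lies in the component of $y$.*

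**Proof.** Put $e(s)=y+s(e-y)$ for $0<s\le1$.

*No three critical points have the same value.* Let $B$ be the set of real centres $b$ for which $u_b$ has three distinct critical points $x,x',x''\in V$ with the same value. On a smooth stratum of the semialgebraic set of such quadruples, differentiation gives
$$db\cdot(x-x')=db\cdot(x-x'')=0.$$
Three distinct points of a sphere are not collinear, so $\dim B\le n-2$. The cone over $B$ with vertex $y$ thus has dimension less than $n$. For generic $e$, no $e(s)$ lies in $B$.

*The family of critical points.* The set
$$\{(x,s):(x,x-e(s))\in\Lambda(W)\}$$
has degree at most $\delta$. Let $G$ be the union of its components through the points over $s=1$. These points are nondegenerate, so $G$ is a curve, unramified over $s=1$.

For all but finitely many $s$, replacing $e$ by $e(s)$ keeps the flag in the open set of Proposition 4. For those $s$ the number of critical points is $\#C_0$. Hence, for almost all $s$, the fibre of $G$ is the whole critical set of $u_{e(s)}$.

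Form $P(s,T)=\prod_x(T-u_{e(s)}(x))$ and the corresponding polynomials $R_k$, as in Section 2. Their coefficients are rational functions of $s$ of degree $O(\delta)$. Indeed, the image of $G$ under $(s,\,u_{e(s)}(x)+\eta x_k)$ is a plane curve of degree at most $2\delta$, and $R_k$ is obtained by differentiating its monic equation at $\eta=0$. Newton's iteration at $s=1$ and Padé approximation compute these coefficients.

Cut $(0,1]$ at their poles and at the zeros of the discriminant of $P$. On each of the resulting $\delta^{O(1)}$ intervals, the real roots of $P$ are distinct continuous functions. They give real critical points by $x_k=R_k/P_T$.

For a component $C$ of $V$, the function $\mu_C(s)=\min_Cu_{e(s)}$ is continuous and is a root of $P$ for almost all $s$. On each interval it therefore equals one fixed root. We find these roots by applying Lemma 11 at one generic parameter value in each interval.

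*Matching at a division point $s_0$.* The one-sided limits of the minimizing points on $C$ exist, and they minimize $u_{e(s_0)}$ on $C$. If no other component has the value $\mu_C(s_0)$, this value identifies the branches of $C$ on the two sides.

Suppose that another component has the same value. Since $e(s_0)\notin B$, there are exactly two such components, and each has a unique minimizer at $s_0$. The branches of $C$ are then identified by their common limit point. All comparisons are made by (S2), one coordinate at a time.

As $s\to0$, the point of $V$ nearest to $e(s)$ tends to $y$. So the lowest real branch on the first interval belongs to the component of $y$. Following the matchings up to $s=1$ gives the required point. $\Box$

**Theorem 13.** *Let $f_1,\dots,f_r\in\mathbb Q[X_1,\dots,X_n]$ be a smooth system of degree at most $d$, given by a division-free straight-line program of size $L$. Let $V$ and $\delta$ be as in Definition 1. There is an arithmetical network of size $(ndL\delta)^{O(1)}$, with generic rational parameters, that computes polynomials $q,p_1,\dots,p_n\in\mathbb Q[T]$ of degree at most $\delta$ and selects real roots $\tau_1,\dots,\tau_b$ of $q$, with the following properties.*

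1. *The points $\xi_i=(p_1(\tau_i),\dots,p_n(\tau_i))$ lie in $V$, and every connected component of $V$ contains exactly one of them.*
2. *For each $i$, the network outputs all Betti numbers modulo two of the component of $\xi_i$.*
3. *Given $y\in V$, the index $i$ of its component is found with $(ndL\delta)^{O(1)}$ operations in $\mathbb Q(y)$, the parameters being generic with respect to $y$.*

**Proof.** Apply Lemma 11 with a generic rational centre $e$, and take for the $\xi_i$ the essential points of index $0$. Theorem 9 gives 1, and Lemma 10 gives the degree bound. Assertion 3 is Lemma 12.

For 2, first apply Lemma 11 with an independent centre $e'$, chosen before $e$. This yields at most $\delta$ essential points, with their indices. Locate each of them by Lemma 12. Arithmetic and sign tests in the field of such a point are simulated over $\mathbb Q$ with polynomial overhead, using its resolution. By Theorem 9, counting these points by component and by index gives the Betti numbers. $\Box$

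**Corollary 14.** *Let $f\in\mathbb Q[X_1,\dots,X_n]$ be nonconstant, of degree $d$ and program size $L$.*

1. *Let $\delta$ be the degree of the smooth system $X_{n+1}f-1$. With $(ndL\delta)^{O(1)}$ operations, the tasks of Theorem 13 can be solved for $\{f>0\}$ and $\{f<0\}$. If the real zero set of $f$ is compact, its Betti numbers modulo two are obtained at the same cost, whatever its singularities.*
2. *Suppose, as in [1], that $f$ is square-free and that its gradient vanishes at no real zero. Then Theorem 13 holds for the real hypersurface $f=0$, with $\delta$ the degree of the smooth system*
$$f,\qquad X_{n+1}(\nabla f\cdot\nabla f)-1 .$$

*In both cases the cost is at most $L^{O(1)}d^{O(n)}$ for $d\ge2$.*

**Proof.** The real variety of the first system projects homeomorphically onto $\{f\ne0\}$, and the sign of $f$ is constant on each component. If the real zero set $S$ of $f$ is compact, Alexander duality gives
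$$H^k(S)\cong\widetilde H_{n-1-k}(\mathbb R^n\setminus S).$$

The real variety of the second system projects homeomorphically onto the real hypersurface. If this system has no complex zero, the hypersurface has no real point. Otherwise it is a smooth system, because $\nabla f\ne0$ at all its zeros. The last assertion follows from Remark 2. $\Box$
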